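\documentclass[a4paper,11pt]{article}
\usepackage[left=2cm,right=2cm,top=2.3cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\avg}{avg}

\title{Long waves and Fermi-Pasta-Ulam-Tsingou: \\ equipartition of energy in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the energy fluctuations of a weakly anharmonic Fermi-Pasta-Ulam-Tsingou (FPUT) chain relax to equipartition, uniformly as the number of particles tends to infinity. The potential is $z^2/2+\e v(z)$, where $v$ is any polynomial of degree at least four that is bounded below. The dynamics is Hamiltonian and the initial data are drawn from the Gibbs measure. For all but finitely many values of the tension, and in the limit $\e\to0$, the energy of every packet of modes relaxes within a time $\e^{-2-\delta}$, for any $\delta>0$. The exponent $2$ is sharp. The proof does not pass through a kinetic equation. It uses the fact that long unidirectional waves travel at the edge of the light cone, where the rest of the motion cannot catch up with them. These waves carry away the phase coherence that would be needed to undo a collision of four phonons.
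\end{abstract}

\noindent{\bf Keywords:} Fermi-Pasta-Ulam-Tsingou, Equipartition, Thermodynamic limit, Unidirectional waves.

\section{Introduction}

Fermi, Pasta, Ulam and Tsingou expected a small anharmonicity to spread the energy of a chain evenly over its normal modes, and they wanted to know how long this takes. Their computation \cite{FPU} showed no such trend, and most rigorous work since then has aimed at explaining the delay. For long waves the explanation is the proximity of the Korteweg-de Vries (KdV) equation and the Toda chain \cite{ZK,BP06,BM}; see \cite{BP26} for a result at finite total energy. Gallone, Ponno and Rink \cite{GPR} showed that quasi unidirectional waves formally follow the KdV hierarchy to second order, and found an obstruction at third order. They proposed that a loss of integrability of this kind lies behind the eventual thermalization. In the thermodynamic limit, with data drawn from the Gibbs measure, the energies of packets of modes are known to stay frozen for times of almost the inverse temperature \cite{MBC,GMMP}. All these results concern lower bounds for the thermalization time. We refer to \cite{BCM} for a survey.

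Much less is known about whether the chain thermalizes at all. Kinetic theory predicts that an anharmonicity of size $\e$ acts through collisions of four phonons, on the timescale $\e^{-2}$. Lukkarinen and Spohn \cite{LS} analysed the linearised collision operator, and stated its relation to the dynamics as a conjecture. Kinetic limits have been proved for nonlinear Schr\"odinger equations in higher dimensions \cite{LS11,DH}. For the FPUT chain, the available derivations \cite{Wu,VW} stop well before the kinetic time, when no relaxation has yet taken place; see also \cite{GLM}. We know of no proof that packets of modes relax in the deterministic chain in the thermodynamic limit.

The present paper gives such a proof, in the equilibrium setting of \cite{MBC,GMMP,LS}. In short,
\begin{center}
\emph{energy fluctuations in a generic weakly anharmonic FPUT chain reach equipartition, \\ and they do so on the timescale $\e^{-2+o(1)}$, however long the chain is.}
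\end{center}
Perturbation theory controls the motion only before the kinetic time. The difficulty is to exclude that the collisions seen up to then are undone later. We do this with the help of a very long unidirectional wave. Such a wave keeps its shape far beyond the kinetic time, and it moves at essentially the largest speed at which any influence can travel. Once it is ahead of a group of phonons, it therefore stays ahead, whatever these phonons do. On the other hand, while it crosses the four phonons involved in a collision, the cubic part of the force allows them to absorb it, with an amplitude that never vanishes. Comparing these two facts shows that the four phonons must lose their coherence. This makes the collision irreversible.

Several ingredients have precedents. Expanding a generator by polynomial degree is common for stochastic particle systems \cite{LQSY}. Our resolvent estimate is in the spirit of the weak coupling theory of Iorio and O'Carroll \cite{IO}. Propagation bounds for anharmonic systems in equilibrium go back to \cite{MPPT}. The use of states that never return is modelled on the outgoing subspaces of Lax and Phillips \cite{LP}, and deriving a selection rule from the absorption of a very long wave is an idea of Weinberg \cite{We}.

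Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}. In Section \ref{sec:fock} we rewrite the Liouville operator in terms of phonons, and in Section \ref{sec:short} we study the motion before the kinetic time. Section \ref{sec:waves} treats the long unidirectional waves. In Section \ref{sec:deph} we deduce Theorem \ref{thm:main} from a dephasing result, Theorem \ref{thm:deph}, which is proved in Section \ref{sec:proof}.

\section{Formulation of the main result}\label{sec:main}

In terms of the momenta $p_j$ and the elongations $r_j=q_{j+1}-q_j$, the periodic FPUT chain with $n$ particles reads
\begin{equation}\label{eq:fput}
\dot r_j=p_{j+1}-p_j\,,\qquad \dot p_j=W'(r_j)-W'(r_{j-1})\,,\qquad j\in\Z/n\Z\,.
\end{equation}
We take $W(z)=\frac12z^2+\e v(z)$, where $\e>0$ is small and $v$ is a fixed polynomial of degree at least four, bounded below. For a fixed tension $\sigma\in\R$ we consider the conserved quantity and the invariant Gibbs measure
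$$H=\sum_j\Big(\frac12p_j^2+W(r_j)-\sigma r_j\Big)\,,\qquad d\mu\propto e^{-H}\prod_j dp_j\,dr_j\,.$$
With $\xi$ a standard Gaussian variable, the effective cubic and quartic coefficients are
$$\alpha:=\tfrac12\,\E\,v'''(\sigma+\xi)\,,\qquad \beta:=\tfrac16\,\E\,v''''(\sigma+\xi)\,.$$
Both are nonzero polynomials in $\sigma$. Hence $\alpha\beta\ne0$ for all but finitely many tensions. For $\sigma=0$ and $v=\alpha z^3/3+\beta z^4/4$ they are the usual FPUT parameters.

We merge the variables into one sequence, $y_{2j}:=r_j-\sigma$ and $y_{2j-1}:=p_j$, indexed by $x\in\Z/2n\Z$. For $k\in\frac\pi n\Z$ let $e_k(x):=(2n)^{-1/2}e^{ikx}$. If $0<k<\pi$, then $|\sum_xe_k(x)y_x|^2$ is the harmonic energy of the travelling normal mode with wave number $2k$ and frequency
$$\omega(k):=2\sin k\,.$$
A Riemann integrable function $\phi:[0,\pi]\to\R$, for example the indicator of an interval, defines a packet of modes. Its energy and its autocorrelation under $\mu$ are
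$$\cE_\phi:=\sum_{0<k<\pi}\phi(k)\Big|\sum_xe_k(x)y_x\Big|^2\,,\qquad C_\phi(t):=\frac1n\Cov\big(\cE_\phi(t),\cE_\phi(0)\big)\,.$$
We write $\langle\phi\rangle:=\frac1\pi\int_0^\pi\phi\,dk$. Equipartition means that the packet holds the share $\langle\phi\rangle$ of $H$.

\begin{theorem}\label{thm:main}
Assume that $\alpha\beta\neq0$, and fix $\phi$ and $\delta>0$. The following limits hold as $\e\to0$, uniformly in $n\ge\e^{-3}$.
\begin{itemize}
\item[i)] Uniformly in $\tau\ge\e^{-2-\delta}$,
$$\frac1n\Var\Big(\frac1\tau\int_0^\tau\cE_\phi(t)\,dt-\langle\phi\rangle H\Big)\to0\qquad\mbox{and}\qquad\frac1\tau\int_0^\tau\big|C_\phi(t)-\langle\phi\rangle^2\big|^2dt\to0\,.$$
\item[ii)] Uniformly in $|t|\le\e^{-2+\delta}$, we have $C_\phi(t)\to\langle\phi^2\rangle$.
\end{itemize}
\end{theorem}

\noindent The main assertion is part {\it i)}. Part {\it ii)} is a by-product of the proof, and shows that the exponent $2$ cannot be lowered.

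\begin{remark}
For $v=z^4/4$, a rescaling identifies our system with the $\beta$-chain $W=z^2/2+z^4/4$ at temperature $\e$ and tension $\sigma\sqrt\e$. Here $\alpha=3\sigma$ and $\beta=1$. For every $\sigma\ne0$ the thermalization time is thus the specific energy to the power $-2+o(1)$.
\end{remark}

\begin{remark}
Part i) implies that $\Cov(G,\cE_\phi-\langle\phi\rangle H)=o(\sqrt{n\Var G})$ for every constant of motion $G\in L^2(\mu)$. No locality or smoothness of $G$ is needed. Thus $H$ is the only constant of motion that the packets can detect, in contrast with the Toda chain \cite{GMMP}. The choice $\phi=\cos k$ shows that the Drude weight of the heat current tends to zero with $\e$. One may also condition $\mu$ on any event of probability bounded below, for instance on the packet having an excess energy $\lambda\sqrt n$ with $\lambda$ fixed. In time average, that excess is then redistributed over all modes.
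\end{remark}

\begin{remark}
The theorem concerns deviations of order $\sqrt n$ from equilibrium. It does not give ergodicity at fixed $\e$, nor the kinetic equation conjectured in \cite{LS}. Part i) leaves open the $\beta$-chain at exactly zero tension. It also leaves open a fixed potential with a cubic term at low temperature, as in \cite{GPR}, for which the cubic coupling is of order $\sqrt\e$ rather than $\e$.
\end{remark}

\section{Phonons and vertices}\label{sec:fock}

Replacing $v$ by $v(\sigma+\cdot)$, we may assume $\sigma=0$. All estimates are uniform in $n\ge\e^{-3}$. We write $A\lesssim B$ for $A\le CB$, and $A\lessapprox B$ if $A\le C_\nu\e^{-\nu}B$ for every $\nu>0$. A quantity is \emph{negligible} if it is $\mathcal O(\e^N)$ for every $N$. The norm of $L^2(\mu)$ is $\|\cdot\|$.

Put $W_x:=W$ for even $x$ and $W_x(z):=z^2/2$ for odd $x$. The $y_x$ are independent, with densities proportional to $e^{-W_x}$, and \eqref{eq:fput} becomes
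$$\dot y_x=W'_{x+1}(y_{x+1})-W'_{x-1}(y_{x-1})\,.$$
Let $h_0=1,h_1,\dots$ be the orthonormal polynomials of $y_x$, with positive leading coefficients. They are the Hermite polynomials for odd $x$, and their coefficients differ from the Hermite ones by $\mathcal O(\e)$ for even $x$. The products $\prod_xh_{m_x}(y_x)$ form an orthonormal basis of $L^2(\mu)$. We call such a product a configuration with $m_x$ \emph{phonons} at $x$, and define $a_xh_m(y_x):=\sqrt m\,h_{m-1}(y_x)$. This identifies $L^2(\mu)$ with the bosonic Fock space over $\ell^2(\Z/2n\Z)$. We write $a^*(f):=\sum_xf_xa_x^*$.

Polynomials of degree at most $M$ are the vectors with at most $M$ phonons. Our constants may depend on $M$, which always stays bounded. For such polynomials we have the standard hypercontractive bound
\begin{equation}\label{eq:hyp}
\|G\|_{L^r(\mu)}\le C_{r,M}\|G\|\,,\qquad r<\infty\,,
\end{equation}
since the variables are independent and their moments converge as $\e\to0$; see \cite[Section 3]{MOO}.

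Let $\partial_x:=\partial/\partial y_x$ and $d_x:=a_{x+1}-a_{x-1}$. We have $W_x'=\partial_x+\partial_x^*$, and $\partial_x=a_x$ for odd $x$. The Liouville operator is therefore $\sum_{x\ {\rm even}}(d_x^*\partial_x-\partial_x^*d_x)$. For even $x$, the operator $\partial_x$ lowers the number of phonons by at least one and by less than $\deg v$. With $\gamma:=h_1'=1+\mathcal O(\e)$ we can thus write
$$\gamma^{-1}\partial_x=a_x+\sum_{l\ge2}\ \sum_{1\le m\le l}c_{ml}\,(a_x^*)^{m-1}a_x^l\,,\qquad c_{ml}=\mathcal O(\e)\,,$$
where $c_{ml}=0$ if $l-m\ge\deg v$. From $\gamma\sqrt{l!}\,c_{1l}=\E h_l'=\E[W'h_l]=\e\,\E[v'h_l]$ and Gaussian integration by parts we get
\begin{equation}\label{eq:c}
c_{12}=\e\alpha+\mathcal O(\e^2)\,,\qquad c_{13}=\e\beta+\mathcal O(\e^2)\,.
\end{equation}
We rescale time by the harmless factor $\gamma$. Observables then evolve by a unitary group $U(t)=e^{-it\Lambda}$, and on polynomials
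$$-i\Lambda=-i\Omega+V\,,\qquad V=\sum_{m,l}c_{ml}(V_{ml}-V_{ml}^*)\,,\qquad V_{ml}:=\sum_{x\ {\rm even}}d_x^*(a_x^*)^{m-1}a_x^l\,.$$
Here $\Omega$ multiplies a state with momenta $k_1,k_2,\dots$ by $\sum_i\omega(k_i)$. We put $U_0(t):=e^{-it\Omega}$. The \emph{vertex} $V_{ml}$ absorbs $l$ phonons and emits $m$, and its adjoint does the opposite. On polynomials of bounded degree, finitely many vertices act and they are bounded uniformly in $n$.

It is convenient to keep the phonons labelled. A wave function $f(x_1,\dots,x_m)$, not necessarily symmetric, represents the vector $\sum f(x_1,\dots,x_m)a^*_{x_1}\cdots a^*_{x_m}1$, whose norm is at most $\sqrt{m!}\,\|f\|_{\ell^2}$. A vertex acts as a sum over the subsets of labels that it absorbs, and leaves the other phonons \emph{untouched}. Our estimates hold for each such labelled term, with the $\ell^2$ norm of the wave function.

Statements about positions will always be understood up to a negligible error in norm. They all follow from non-stationary phase, in this form: in a time $|t|\le\e^{-2}$, the group $U_0$ displaces a phonon with momentum in a set $I$ by
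\begin{equation}\label{eq:prop}
t\,\omega'(k)+\mathcal O(\e^{-3/2})\quad\mbox{for some }k\in I\,.
\end{equation}
We call $\omega'(k)=2\cos k$ its velocity. The phonons under consideration always lie in an arc much shorter than $n$, so left and right are well defined.

Finally, we record that
\begin{equation}\label{eq:J}
\Big\|\frac{\cE_\phi-\E\cE_\phi}{\sqrt n}-J_\phi\Big\|+\Big\|\frac{H-\E H}{\sqrt n}-J_1\Big\|\lesssim\e\,,\qquad J_\phi:=\frac1{\sqrt n}\sum_{0<k<\pi}\phi(k)\,a^*(e_k)a^*(e_{-k})1\,.
\end{equation}
Indeed, $\cE_\phi$ is a quadratic form of Hilbert-Schmidt norm $\mathcal O(\sqrt n)$ in the variables $y_x-\E y_x=(1+\mathcal O(\e))h_1(y_x)$, and $h_1^2=1+\sqrt2h_2+\mathcal O(\e)$. The difference $H-\cE_1$ has variance $\mathcal O(1+\e^2n)$. Note that $\Omega J_\phi=0$ and $\|J_\phi\|^2\to\langle\phi^2\rangle$.

\section{The motion before the kinetic time}\label{sec:short}

For $E\in\R$ and $\e^2\le\eta\le1$ let $D:=|\Omega-E|+\eta$.

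\begin{lemma}\label{lem:res}
On polynomials of bounded degree, $\|D^{-1/2}VD^{-1/2}\|\lessapprox\e\eta^{-1/2}$, uniformly in $E$.
\end{lemma}

\begin{proof}
It suffices to treat $V_{ml}$. It conserves total momentum modulo $\pi$. Its kernel, symmetrised in the emitted momenta, is a constant times the total frequency of the emitted phonons. Fix the momenta of the untouched phonons, which only shifts $E$. Fix also the total absorbed momentum $q$ and the total emitted momentum $q'\in\{q,q+\pi\}$. What remains of $D^{-1/2}V_{ml}D^{-1/2}$ has rank one and squared norm $\lesssim\rho_l(q,E)\tilde\rho_m(q',E)$, where
$$\rho_l(q,E):=\avg_{k_1+\dots+k_l=q}\frac1{|\Omega-E|+\eta}\,,\qquad\tilde\rho_m(q,E):=\avg_{k_1+\dots+k_m=q}\frac{\Omega^2}{|\Omega-E|+\eta}\,.$$
We must show that $\rho_l\tilde\rho_m\lessapprox1/\eta$. We may assume $|E|\lesssim1$, and then $\tilde\rho_m\lesssim1+E^2\rho_m$. Since $1/n\le\eta$, the averages $\rho_l$ are comparable to the corresponding integrals.

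For two phonons, $\Omega=\pm A\cos(k_1-q/2)$ with $A:=4|\sin(q/2)|$. The average over $\theta$ of $\eta'/((A\cos\theta-E)^2+\eta'^2)$ is at most $|(E+i\eta')^2-A^2|^{-1/2}$. Summing over dyadic $\eta'\ge\eta$ gives
\begin{equation}\label{eq:rho2}
\rho_2(q,E)\lessapprox(|E-A|+\eta)^{-1/2}(|E+A|+\eta)^{-1/2}\,.
\end{equation}
In particular $\rho_2\lessapprox\eta^{-1/2}(|E|+A+\eta)^{-1/2}$. As $\rho_{l+1}(q,E)=\avg_k\rho_l(q-k,E-\omega(k))$, we obtain
\begin{equation}\label{eq:half}
\rho_l\lessapprox\eta^{-1/2}\quad(l\ge3)\,,\qquad\tilde\rho_m\lessapprox\eta^{-1/2}\quad(m\ge2)\,.
\end{equation}
We claim that moreover
\begin{equation}\label{eq:rho34}
\rho_3(q,E)\lessapprox(\sin q)^{-2}\,,\qquad\rho_l\lessapprox1\quad(l\ge4)\,.
\end{equation}
The function $\rho_4$ is bounded by a constant times the convolution $\rho_2*\rho_2$ in $(q,E)$, hence by $C\iint\rho_2^2\,dE\,dq\lessapprox1$. This proves the second bound. For the first, \eqref{eq:rho2} gives $\rho_3\lessapprox\avg_k(|g(k)|+\eta^2)^{-1/2}$, where
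$$g(k):=u^2-2+2\cos(q-k)\,,\qquad u:=E/2-\sin k\,.$$
Put $\zeta:=|g|+|g'|+|g''|$. We have $\cos(q-k)=1-u^2/2+\mathcal O(\zeta)$ and $\sin(q-k)=u\cos k+\mathcal O(\zeta)$. Adding the squares, and computing $g+g''$, we find
$$u^2(4\sin^2k-u^2)=\mathcal O(\zeta)\,,\qquad u^2+2u\sin k-2\sin^2k=\mathcal O(\zeta)\,.$$
These two forms in $(u,\sin k)$ have no common real zero except the origin. Hence $|u|+|\sin k|\lesssim\zeta^{1/4}$, and so $|\sin q|\le|\sin k|+|\sin(q-k)|\lesssim\zeta^{1/4}$. Since $g$ is a trigonometric polynomial of degree two, the circle splits into boundedly many intervals on each of which one of $|g|,|g'|,|g''|$ is $\gtrsim\sin^4q$. The set $\{|g|\le\lambda\}$ therefore has measure $\lesssim\sqrt\lambda/\sin^2q$. This proves \eqref{eq:rho34}.

The cases $l\ge3$ now follow from \eqref{eq:half}, \eqref{eq:rho34} and $\tilde\rho_1\le4\sin^2q/\eta$. For $l=m=2$ we have $\rho_2\tilde\rho_2\lessapprox\eta^{-1}+E^2\eta^{-1}(|E|+\eta)^{-1}\lesssim\eta^{-1}$. For $l=2$ and $m=1$,
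$$\rho_2\tilde\rho_1\lessapprox A^{3/2}\big(\big||E|-A\big|+\eta\big)^{-1/2}\big(\big||E|-|\omega(q)|\big|+\eta\big)^{-1}.$$
Here $|\omega(q)|=A|\cos(q/2)|\le A-A^3/32$, so one of the two brackets is $\gtrsim A^3+\eta$. In either case the right hand side is $\lesssim1/\eta$.
\end{proof}

The Dyson terms are defined by $U_m(t):=\int_0^tU_0(t-t')VU_{m-1}(t')\,dt'$.

\begin{lemma}\label{lem:dyson}
Fix $\nu>0$ and $m\ge1$. On polynomials of bounded degree, and for $|t|\le\e^{-2+\nu}$,
$$\|U_m(t)\|+\Big\|U(t)-\sum_{j<m}U_j(t)\Big\|\lessapprox\big(\e\sqrt{|t|}\big)^m.$$
\end{lemma}

\begin{proof}
The case $|t|\le1$ is trivial, and we may assume $t\ge1$. Let $\eta=1/t$ and $R_0:=(\eta+i(\Omega-E))^{-1}$. Laplace inversion gives $U_m(t)=\frac e{2\pi}\int e^{-iEt}R_0(VR_0)^m\,dE$. Large $|E|$ contribute $\mathcal O(\e^m)$. For bounded $E$, Lemma \ref{lem:res} gives
$$|\langle G,R_0(VR_0)^mG'\rangle|\lessapprox(\e\sqrt t)^m\|D^{-1/2}G\|\,\|D^{-1/2}G'\|\,,$$
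and $\int_{|E|\le C}\|D^{-1/2}G\|^2dE\lessapprox\|G\|^2$. This bounds $U_m$. For the remainder, take $N$ large in the identity $U(t)=\sum_{j\le N}U_j(t)+\int_0^tU(t-t')VU_N(t')\,dt'$.
\end{proof}

We call two phonons \emph{transversal} if their velocities lie in two fixed disjoint compact intervals.

\begin{remark}\label{rmk:small}
Suppose that a vertex absorbs two transversal phonons, possibly with others, and emits at least two. If the vertex is $V_{22}^*$, suppose also that $|\sin q|\gtrsim1$. Then its contribution to $U_1(t)$ is only $\lessapprox\e|t|^{1/4}\le\e^{1/2}$. Indeed, in the proof of Lemma \ref{lem:res} the average over the absorbed momenta is now $\lessapprox1$, because $|\partial_{k_1}\Omega-\partial_{k_2}\Omega|\gtrsim1$. The average over the emitted momenta is $\lessapprox\eta^{-1/2}$, by \eqref{eq:rho2} and \eqref{eq:half}.
\end{remark}

It suffices to prove Theorem \ref{thm:main} for $\delta\le1/(100\deg v)$. For the rest of the paper we set
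$$T:=\e^{-2-\delta}\,,\qquad s:=\e^{\delta/40}\,,\qquad\ell:=s^2\e^{-2}\,,\qquad K:=s^{-1/4}\,.$$
Over a time of order $\ell$, each vertex costs a factor $\e\sqrt\ell=s$. To measure the part of a vector that stays coherent up to time $T$, we use the norm
$$\|Y\|_*:=\sup_{E\in\R}\big\|(1+T^2(\Lambda-E)^2)^{-1/8}\,Y\big\|\ \le\ \|Y\|\,.$$
It is invariant under $U(t)$. It is also invariant under the antiunitary map $\Theta$ that combines complex conjugation with the reflection $y_x\mapsto y_{-x}$. This map reflects positions and preserves momenta. It satisfies $\Theta U(t)=U(-t)\Theta$, and likewise for $U_0$.

\begin{lemma}\label{lem:spread}
Let $Y$ have a bounded number of phonons, two of which are transversal and at distance $\lesssim L$, where $\ell\le L\le\e^{-2}$. Then $\|Y\|_*\lessapprox\e\sqrt L\,\|Y\|$, up to a negligible error.
\end{lemma}

\begin{proof}
Let $\eta=\e^{2-\nu}$ with $\nu>0$ arbitrarily small, and let $f$ be the wave function of $Y$. By \eqref{eq:prop}, $\langle f,U_0(t)f\rangle$ is negligible for $CL\le|t|\le\e^{-2}$. Taking the Laplace transform gives $\langle f,\eta'(\eta'^2+(\Omega-E)^2)^{-1}f\rangle\lesssim L\|f\|^2$ for all $\eta'\ge\eta$. A dyadic sum yields $\|D^{-1/2}Y\|^2\lessapprox L\|f\|^2$.

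Next, write $R:=(\eta+i(\Lambda-E))^{-1}=\sum_{j<N}R_0(VR_0)^j+R(VR_0)^N$, with $N$ large. Lemma \ref{lem:res} gives $\eta\|RY\|\lesssim\sqrt\eta\,\|D^{-1/2}Y\|$. This bounds the spectral projection of $Y$ on $|\Lambda-E|\le\eta$. Outside this interval, the weight in $\|\cdot\|_*$ is at most $(T\eta)^{-1/4}\le s^{10}\le\e\sqrt L$.
\end{proof}

\section{Long unidirectional waves}\label{sec:waves}

This section contains the only information on the motion beyond the kinetic time that we need. We first show that no influence travels noticeably faster than sound.

\begin{lemma}\label{lem:cone}
Let $G$ be a polynomial of bounded degree in the variables of an arc $I$ of length $\lesssim\e^{-2}$. Let $0\le t\le\e^{-2-2\delta}$ and $d\ge\e^{-3/2}$, and let $I'$ be the set of sites within distance $2t+d$ of $I$. Then, for every $N$,
$$\big\|U(t)G-\E[\,U(t)G\mid y_x,\ x\in I'\,]\big\|\le C_Nd^{-N}\|G\|\,.$$
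\end{lemma}

\begin{proof}
We may assume that $I'$ is not the whole ring. Let $y,y'$ be two solutions whose initial data have law $\mu$, agree on $I'$, and are independent outside $I'$. By stationarity, the supremum of $|y_x|$ over a unit time interval has bounded moments of all orders. So, except on an event of probability $\mathcal O(d^{-N})$, both solutions are bounded by $\varrho:=d^{1/100}$ up to time $t$, on $I'$ and its two neighbouring sites. The difference $z=y-y'$ then satisfies
$$\dot z_x=z_{x+1}-z_{x-1}+\mathcal O(\e\varrho^2)(|z_{x+1}|+|z_{x-1}|)\,,\qquad x\in I'\,.$$
Let $\kappa:=\e^{1/3}$, $m_x:=\exp(\kappa\,{\rm dist}(x,I'^c))$ and $S:=\sum_{x\in I'}m_x^2z_x^2$. Summing by parts and using $|m_x^2-m_{x+1}^2|\le2m_xm_{x+1}\sinh\kappa$, we find
$$\dot S\le(4\kappa+C\e\varrho^2)S+C\varrho^2\,,\qquad S(0)=0\,.$$
For $x\in I$ this gives $z_x(t)^2\le C\varrho^2t\exp(C\e\varrho^2t-2\kappa d)$. Since $\e\varrho^2t\le\e^{-1.02}\varrho^2$ and $\kappa d\ge\e^{-1.1}\varrho^2$, this is smaller than any power of $1/d$. The coefficients of $G$ and their number are polynomially bounded in $d$ when $\|G\|=1$. Using \eqref{eq:hyp} on the exceptional event, we conclude that $G(y(t))-G(y'(t))$ is $\mathcal O(d^{-N})\|G\|$ in $L^2$. This implies the claim.
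\end{proof}

We call a phonon \emph{long} if its momentum satisfies $|k|\le2K/\ell$. Long phonons move to the right at the speed of sound. The next lemma says that a state in which they have got ahead does not come back.

\begin{lemma}\label{lem:escape}
Let $Z$ and $P$ have $m$ phonons, with wave functions of norm $\lesssim1$ that are invariant under even translations, and with all mutual distances at most $\e^{-2}$. Let $1\le p<m$, $p\le\deg v$ and $g\gtrsim\ell$. Assume that
\begin{itemize}
\item[a)] in $P$, the first $p$ phonons are long and lie at least $2g$ to the right of all the others;
\item[b)] in $Z$, the $p$-th and the $(p+1)$-st phonon, counted from the right, are at distance at most $g$.
\end{itemize}
Then $\|Z\|_*\lesssim\|U(t')Z-P\|_*+s^{10}$ for all $0\le t'\le\e^{-2}$.
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{eq:orth}
|\langle Z,U(t)P\rangle|\lesssim\e^{1/2}\qquad\mbox{for }0\le t\le\e^{-2-2\delta}\,.
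\end{equation}
Fix an even real $\theta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\varphi$ be the kernel of the Fourier multiplier $\theta(\ell k/2K)$. Then $\|\varphi\|_{\ell^1}\lesssim1$ and $\|\varphi\|_{\ell^2}^2\lesssim K/\ell$. Convolution with $\varphi$ in the first $p$ variables leaves $P$ unchanged. In this convolution we truncate $\varphi$ to $|x|\le\ell/\sqrt K$, and $P$ to the positions allowed by the assumptions. We truncate $Z$ likewise. All of this causes negligible errors.

Cut the ring into arcs of length between $\e^{-2}$ and $2\e^{-2}$. Write $Z=\sum_IZ_I$ and $P=\sum_IP_I$, according to the arc that contains the last labelled phonon. By translation invariance, each piece has norm $\lesssim(\e^2n)^{-1/2}$. Writing out the convolution and using Cauchy-Schwarz, we get
\begin{equation}\label{eq:split}
P_I=\sum_jB_jG_j\,,\qquad\sum_j\|G_j\|\lesssim\Big(\frac K{\e^2\ell}\Big)^{p/2}(\e^2n)^{-1/2}\le\e^{-0.01}(\e^2n)^{-1/2}\,.
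\end{equation}
Each $B_j$ has the form $a^*(f_1)\cdots a^*(f_p)1$, where the $f_i$ are normalised translates of $\varphi$. Each $G_j$ is a polynomial of mean zero in variables that lie at least $2g-\ell/\sqrt K$ to the left of those of $B_j$.

Let $S_t$ be the translation by the even integer nearest to $2t$, and let $f=f_i$. Only the vertices $V_{1l}^*$ act on one phonon, and they contain the difference $d_x$. Hence $\|VU_0(t)a^*(f)1\|\lesssim\e K/\ell$. By Duhamel's formula, \eqref{eq:hyp} and the invariance of $\mu$,
$$\|(U(t)-S_t)a^*(f)1\|_{L^r}\lesssim t\,\e K/\ell+t(K/\ell)^3+K/\ell\lesssim\e^{0.9}\,.$$
Multiplication by $h_1(y_x)$ equals $a_x+a_x^*$ plus a symmetric one-site operator of size $\mathcal O(\e)$ that annihilates constants. So $B_j$ differs by $\mathcal O(\e)$ from the Gaussian Wick product of the functions $a^*(f_i)1$, which is a polynomial in these $p$ functions with bounded coefficients. Both $U(t)$ and $S_t$ are multiplicative. H\"older's inequality and \eqref{eq:hyp} therefore give
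$$\|U(t)(B_jG_j)-(S_tB_j)\,U(t)G_j\|\lesssim\e^{0.9}\|G_j\|\,.$$
By Lemma \ref{lem:cone} with $d=\e^{-3/2}$, interpolated with \eqref{eq:hyp}, we may replace $U(t)G_j$ here by its conditional expectation. This is a function of mean zero whose variables lie more than $g$ to the left of those of $S_tB_j$. We know nothing else about it, but each of its configurations contains at least one phonon. In every configuration of the product, the $p$-th and $(p+1)$-st phonon from the right are thus more than $g$ apart. By {\it b)}, the product is orthogonal to every $Z_{I'}$.

With \eqref{eq:split} we obtain $|\langle Z_{I'},U(t)P_I\rangle|\lesssim\e^{0.89}(\e^2n)^{-1}$. We use this for the $\mathcal O(\e^{2-2\delta}n)$ pairs of arcs at distance at most $10\e^{-2-2\delta}$. For a pair at a larger distance $d$, Lemma \ref{lem:cone} and $\E Z_{I'}=0$ give the bound $C_Nd^{-N}(\e^2n)^{-1}$. Summing over all pairs proves \eqref{eq:orth}.

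Now fix $E$ and consider the operator
$$\Pi:=(1+iT(\Lambda-E))^{-1/2}=\int_0^\infty\frac{e^{-u}}{\sqrt{\pi u}}\,e^{iETu}\,U(Tu)\,du\,.$$
It involves positive times only, so \eqref{eq:orth} gives $|\langle Z,\Pi P\rangle|\lesssim\e^{1/2}\le s^{20}$. By the spectral theorem, $|\Pi|\le\sqrt2\,{\rm Re}\,\Pi$ and $\|\Pi(e^{iEt'}U(t')-1)\|\lesssim\sqrt{t'/T}\le s^{20}$. Hence
$$\langle Z,|\Pi|Z\rangle\lesssim|\langle Z,\Pi U(t')Z\rangle|+s^{20}\lesssim\|Z\|_*\,\|U(t')Z-P\|_*+s^{20}\,.$$
The supremum over $E$ of the left hand side is $\|Z\|_*^2$, and the lemma follows.
\end{proof}

\section{A dephasing theorem}\label{sec:deph}

By a \emph{resonance} we mean four momenta $k_i\in(-\pi,\pi)\setminus\{0\}$ with
\begin{equation}\label{eq:res}
k_1+k_2+k_3+k_4=\pi\ \ {\rm mod}\ 2\pi\,,\qquad\omega(k_1)+\omega(k_2)+\omega(k_3)+\omega(k_4)=0\,.
\end{equation}
These are the collisions that redistribute energy. A resonance is \emph{regular} if its four velocities are distinct. The amplitude for absorbing a long phonon will turn out to be proportional to
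$$\Gamma(k):=\sum_{i=1}^4\cot(k_i/2)\,.$$

\begin{lemma}\label{lem:charge}
At every resonance $|\Gamma|\ge2$. The resonances that are not regular lie on finitely many curves.
\end{lemma}

\begin{proof}
Let $u_j:=\cot(k_j/2)$ and $\wp(z):=\prod_j(z+u_j)=z^4+\Gamma z^3+b_2z^2+b_3z+b_4$. We have $e^{ik_j}=(u_j+i)/(u_j-i)$ and $\sin k_j=2\,{\rm Re}\,(u_j+i)^{-1}$. So \eqref{eq:res} says that $\wp(i)$ and $\wp'(i)/\wp(i)$ are purely imaginary. This means that $1-b_2+b_4=0$ and $2b_2-4=0$. Thus $b_2=2$, $b_4=1$ and $\Gamma^2=\sum_ju_j^2+4$.

Two velocities, say the first two, coincide when $u_1=\pm u_2$. If $u_1=-u_2$, then $b_2=2$ gives $u_3u_4>0$, while $b_4=1$ gives $u_3u_4<0$. If $u_1=u_2$, then the two equations determine $u_3u_4$ and $u_3+u_4$ as rational functions of $u_1$.
\end{proof}

Fix a regular resonance $k^0$ and a small constant $c>0$. Let $F(k_1,\dots,k_4)$ be real, smooth and supported within distance $c$ of $k^0$. Let $Q_F$ be the vector whose wave function has Fourier transform $F$, with the convention $\hat f(k)=\sum_xf_xe^{-ikx}$. It describes four mutually transversal phonons at the origin. Let $\chi\in C_c^\infty(-c,c)$ be real and even, with integral $1$. We spread a vector $G$ over space and time by setting
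$$[G]:=\frac1{\sqrt{n\ell}}\sum_{x\ {\rm even}}\int\chi(u/\ell)\,U_0(u)G^x\,du=\sqrt{\frac\ell n}\;\hat\chi(\ell\Omega)\sum_{x\ {\rm even}}G^x\,,$$
where $G^x$ is the translate of $G$ by $x$. In momentum variables,
\begin{equation}\label{eq:norm}
\|[Q_F]\|^2\lesssim\avg_{k_1+\dots+k_4=\pi}\ell\,|\hat\chi(\ell\Omega)F|^2\lesssim1\,,
\end{equation}
by transversality. The vectors $U_0(\mp\lambda\ell)[Q_F]$ describe four phonons before and after they meet. Lemma \ref{lem:spread} bounds their norm $\|\cdot\|_*$ by $s$, which is exactly the amplitude of the collision itself. The following improvement is the key step.

\begin{theorem}\label{thm:deph}
Assume that $\alpha\ne0$. For every regular resonance there is a $\lambda>1$ such that, for $c$ small enough and $F,\chi$ as above,
$$\big\|U_0(\pm\lambda\ell)[Q_F]\big\|_*\lessapprox s^{9/8}\,.$$
\end{theorem}

\noindent The proof is given in the next section. We first show how the main result follows.

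\begin{proof}[Proof of Theorem \ref{thm:main}]
Part {\it ii)} follows from \eqref{eq:J} and Lemma \ref{lem:dyson} with $m=1$, since $U_0(t)J_\phi=J_\phi$.

For part {\it i)}, put $A_\pm:=U_0(\pm\lambda\ell)[Q_F]$. By Lemma \ref{lem:dyson}, the vector $U(2\lambda\ell)A_--A_+-U_1(2\lambda\ell)A_-$ has norm $\lessapprox s^2$. Theorem \ref{thm:deph} therefore gives
\begin{equation}\label{eq:U1}
\|U_1(2\lambda\ell)A_-\|_*\lessapprox s^{9/8}\,.
\end{equation}
We go through the vertices in this term. A vertex that absorbs at most two phonons leaves two transversal ones untouched. By Lemmas \ref{lem:dyson} and \ref{lem:spread} it contributes $\lessapprox s^2$. A vertex that absorbs at least three and emits at least two contributes $\lessapprox\e^{1/2}$, by Remark \ref{rmk:small}. The vertex $V_{14}$ gives zero, because the emitted momentum is $0$ or $\pi$, where $\omega$ vanishes.

Only $V_{13}$ remains. The vector $V_{13}U_0(t)Q_F$ decays faster than any power of $t$, as the phonons separate. Up to negligible errors we may thus compute on $\Z$ and integrate over all times. The contribution of $V_{13}$ is then
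$$c_{13}\,U_0(\lambda\ell)\,[G]\,,\qquad G:=\int_\R U_0(-t)V_{13}U_0(t)Q_F\,dt\,.$$
If the untouched phonon has momentum $k_i$, then in $[G]$ the emitted one has momentum $-k_i$ or $\pi-k_i$. In the second case $|\Omega|=2|\omega(k_i)|\gtrsim1$, and the factor $\hat\chi(\ell\Omega)$ is negligible. In the first case $\Omega=0$, the vertex supplies a factor $\omega(k_i)$, and the time integral imposes \eqref{eq:res}. So the contribution is a nonzero numerical constant times $c_{13}\sqrt\ell\,J_{\phi_F}$, where the smooth function $\phi_F$ is defined by
$$\int_0^\pi\phi_F\,\psi\,dk=\int F(k)\sum_{i=1}^4\omega(k_i)\psi(|k_i|)\ \delta\Big(\sum_jk_j-\pi\Big)\,\delta\Big(\sum_j\omega(k_j)\Big)\,dk\qquad\mbox{for all }\psi\,.$$
(The first Dirac function is $2\pi$-periodic.) By \eqref{eq:c}, $c_{13}\sqrt\ell=(\beta+\mathcal O(\e))s$. Since $\beta\ne0$, we conclude from \eqref{eq:U1} that $\|J_{\phi_F}\|_*\lessapprox s^{1/8}$, which tends to zero.

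Suppose that $\psi\in L^2(0,\pi)$ is orthogonal to all $\phi_F$, for all regular resonances. By Lemma \ref{lem:charge}, $\sum_i\omega(k_i)\psi(|k_i|)=0$ at almost every resonance. We now use the classification of collisional invariants in \cite[Theorem 2.2]{LS}. It states the following, with $\varpi(x):=|\sin(x/2)|$. Let $f$ be $2\pi$-periodic and locally integrable, and suppose that $f(x)+f(y)=f(z)+f(x+y-z)$ almost everywhere on the surface $\varpi(x)+\varpi(y)=\varpi(z)+\varpi(x+y-z)$. Then $f=c_1+c_2\varpi$ almost everywhere.

Write the four arguments as $2k_1,2k_2,-2k_3,-2k_4\in(0,2\pi)$ modulo $2\pi$. The surface then consists of the trivial solutions $z=x$ and $z=y$, for which $\sum_ik_i=0$, and of resonances in our sense \cite[Section 3]{LS}. The result thus applies to $f(2k):=\psi(k)\sin k$, and gives $\psi=c_1/\sin k+c_2$. As $\psi$ is square integrable, it is constant.

The closed span of the $\phi_F$ in $L^2(0,\pi)$ therefore contains $\phi_0:=\phi-\langle\phi\rangle$. Since $\|J_f\|_*^2\le\|J_f\|^2\to\langle f^2\rangle$ for every Riemann integrable $f$, we obtain $\|J_{\phi_0}\|_*\to0$. Let $\mathfrak m$ be the spectral measure of $J_{\phi_0}$ for $\Lambda$. For $\tau\gtrsim T$,
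$$\frac1\tau\int_0^\tau|\langle J_{\phi_0},U(t)J_{\phi_0}\rangle|^2dt\lesssim\iint\frac{d\mathfrak m(E)\,d\mathfrak m(E')}{1+\tau^2(E-E')^2}\lesssim\|J_{\phi_0}\|_*^2\,,\qquad\Big\|\frac1\tau\int_0^\tau U(t)J_{\phi_0}\,dt\Big\|\lesssim\|J_{\phi_0}\|_*\,.$$
Part {\it i)} now follows from \eqref{eq:J}, the conservation of $H$, and $\langle J_1,J_{\phi_0}\rangle\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:deph}}\label{sec:proof}

We add a long phonon, the \emph{probe}, and let it cross the four phonons after they have met. Lemma \ref{lem:escape} will show that the states before and after the crossing both have norm $\|\cdot\|_*$ much smaller than $s^2$. Up to errors of the same size, they differ by the term in which the probe is absorbed. That term is of order $s$ times the vector we want to estimate.

Since $\Theta[Q_F]=[Q_F]$, it suffices to treat the plus sign in Theorem \ref{thm:deph}. We write
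$$Y\equiv Y'\qquad\mbox{if}\qquad\|Y-Y'\|_*\lessapprox s^{17/8}\,.$$

\paragraph{The probe.}
Label the four phonons so that their velocities at $k^0$ are $w_1<w_2<w_3<w_4<2$. We call them \emph{short}. With $x_*:=-(2-w_1)\ell$, define the wave function $b$ of the probe by
$$\hat b(k):=\sqrt\ell\,\hat\chi(\ell k)\,\theta(\ell k/K)\,e^{-ikx_*}\,.$$
It is long, and it differs negligibly from $\ell^{-1/2}\chi((x-x_*)/\ell)$. By Lemma \ref{lem:charge} the function $F/\Gamma$ is smooth if $c$ is small. We set
$$X(t):=U_0(t)\,[\,a^*(b)Q_{F/\Gamma}\,]\,.$$
As in \eqref{eq:norm}, $\|X(t)\|\lesssim1$. Up to a common translation, and to errors $\mathcal O(c(\ell+|t|))$, the probe in $X(t)$ is at $x_*+2t$ and the short phonons are at $w_it$. The probe thus meets the leftmost short phonon at time $\ell$, and the rightmost at time $t_*:=\ell(2-w_1)/(2-w_4)$. Put
$$t_0:=\ell/4\,,\qquad t_1:=3\ell/4\,,\qquad t_2:=t_*+\ell=:\lambda\ell\,,\qquad t_3:=t_*+3\ell\,.$$
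For $c$ small enough the following holds.
\begin{itemize}
\item[(A)] At all times $t_0\le t\le\e^{-2}$, the short phonons are at mutual distances comparable to $t$.
\item[(B)] For $t_0\le t\le t_1$, the probe is at a distance $\gtrsim\ell$ to the left of all short phonons. Its distance to the nearest one is at most $g_-:=\frac5{16}(2-w_1)\ell$ at time $t_1$, and at least $2g_-$ at time $t_0$.
\item[(C)] For $t_2\le t\le t_3$, the probe is at a distance $\gtrsim\ell$ to the right of all short phonons. Its distance to the nearest one is at most $g_+:=\frac54(2-w_4)\ell$ at time $t_2$, and at least $2g_+$ at time $t_3$.
\end{itemize}
Operators that act on other phonons do not affect the relative position of two untouched ones. So (A) remains true for the untouched short phonons in every term of a Dyson expansion. Since vertices are local, \emph{each vertex absorbs at most one short phonon that was untouched so far}.

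We shall prove that
\begin{align}
U(t_0-t_1)X(t_1)&\equiv X(t_0)\,,\label{eq:in}\\
U(t_3-t_2)X(t_2)&\equiv X(t_3)\,,\label{eq:out}\\
U(t_2-t_1)X(t_1)&\equiv X(t_2)-ic_{12}\sqrt\ell\;U_0(t_2)[Q_F]\,.\label{eq:cross}
\end{align}
Each left hand side has the form $U(t'-t)X(t)$ with $t,t'\in[t_0,t_3]$. We expand it by Lemma \ref{lem:dyson}. The term of order zero is $X(t')$.

\paragraph{Terms that can be ignored.}
The terms of order three and higher have total norm $\lessapprox s^3$. A term of order two has norm $\lessapprox s^2$ and contains two untouched short phonons. By Lemma \ref{lem:spread}, its norm $\|\cdot\|_*$ is $\lessapprox s^3$.

At order one, a vertex that absorbs only the probe carries a factor $\omega(k)=\mathcal O(K/\ell)$, and contributes $\mathcal O(\e K)$. A vertex that absorbs the probe and a short phonon, and emits at least two phonons, contributes $\lessapprox\e^{1/2}$ by Remark \ref{rmk:small}. Here $|\sin q|\gtrsim1$, because $q$ is close to some $k_i^0$. All these terms are $\equiv0$.

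Two kinds of terms are left: the splitting of a short phonon by a vertex $V_{1l}^*$, and the absorption of the probe by a short phonon through $V_{12}$.

\paragraph{Splitting of a short phonon.}
Such a term has norm $\lessapprox s$ and three untouched short phonons. Lemma \ref{lem:spread} alone would give only $s^2$. To each emitted momentum $k'\in[-\pi,\pi]$ we apply the partition of unity
$$1=\theta(\ell k'/K)+\big(\theta(Kk')-\theta(\ell k'/K)\big)+\big(1-\theta(Kk')\big)\,.$$
After this, all phonons are still within a distance $\mathcal O(\ell)$ of each other.

Consider first a piece in which some emitted momentum $k_1'$ carries the middle cutoff, so that $K/\ell\le|k_1'|\le2/K$. Let $k$ be the absorbed momentum. Performing the time integral, we bound the squared norm of the piece by a constant times
$$\e^2\sup_{k,\ q'\in\{k,k+\pi\}}\ \avg_{k_1'+\dots+k_l'=q'}\mathbf 1_{K/\ell\le|k_1'|\le2/K}\ \min\big(\ell,|\Delta|^{-1}\big)^2\,,\qquad\Delta:=\sum_j\omega(k_j')-\omega(k)\,.$$
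Recall that $|\sin k|\gtrsim1$. For $l=2$ we have $|\Delta|\gtrsim|k_1'|$, so the average is $\lesssim\ell/K$. For $l\ge3$ it is
$$\lesssim\frac\ell K\ \sup_{|k_1'|\le2/K}\rho_{l-1}\big(q'-k_1',\,\omega(k)-\omega(k_1')\big)\,,\qquad\mbox{with }\eta=1/\ell\,.$$
This supremum is $\lessapprox1$. For $l\ge4$ this is \eqref{eq:rho34}, and for $l=3$ it follows from \eqref{eq:rho2}, because $4|\sin(q'/2)|-|\omega(k)|\gtrsim1$. So the piece has norm $\lessapprox sK^{-1/2}=s^{9/8}$. By Lemma \ref{lem:spread} it is $\equiv0$.

In each remaining piece $Z$, some number $p$ of phonons are long, where $1\le p\le\deg v$. All others have $|k|\ge1/K$, and hence velocity at most $2-K^{-2}/2$. In $P:=U_0(K^3\ell)Z$, the long phonons are therefore at least $K\ell/3$ ahead of the others. Lemma \ref{lem:escape} applies with $g=K\ell/6$. Together with Lemma \ref{lem:dyson} it gives
$$\|Z\|_*\lessapprox\|U_1(K^3\ell)Z\|_*+s^3K^3\,.$$
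Each term of $U_1(K^3\ell)Z$ has norm $\lessapprox s^2K^{3/2}$. We are moving forward in time from $t'\ge t_0$, so (A) applies, and two short phonons remain untouched, at distance $\lesssim K^3\ell$. Lemma \ref{lem:spread} gains a further factor $sK^{3/2}$. Hence $\|Z\|_*\lessapprox s^3K^3=s^{9/4}$, and $Z\equiv0$.

\paragraph{Absorption of the probe.}
By (B) and (C), this term is negligible during $[t_0,t_1]$ and $[t_2,t_3]$. This proves \eqref{eq:in} and \eqref{eq:out}.

The interval $[t_1,t_2]$ contains all four encounters, with a margin of order $\ell$. Up to negligible errors we may again compute on $\Z$ and integrate over all times. The absorption term is then
$$c_{12}\,U_0(t_2)\,[G]\,,\qquad G:=\int_\R U_0(-t)\,V_{12}^{\rm pr}\,U_0(t)\,a^*(b)Q_{F/\Gamma}\,dt\,,$$
where $V_{12}^{\rm pr}$ is the part of $V_{12}$ that absorbs the probe and one short phonon. On a pair with wave functions $b$ and $f$, this vertex forms $(1+(-1)^x)b_xf_x$ and applies the multiplier $-i\omega$. The part without $(-1)^x$ gives, at momentum $k$,
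$$-i\omega(k)\int\hat b(k_0)\hat f(k-k_0)\,\delta\big(\omega(k)-\omega(k_0)-\omega(k-k_0)\big)\,dk_0=\frac{-2i\sin k}{2-2\cos k}\,\hat b(0)\hat f(k)=-i\sqrt\ell\,\cot(k/2)\,\hat f(k)\,.$$
Indeed, $k_0=0$ is the only zero of the argument of the Dirac function on the support of the integrand. In the part with $(-1)^x$ this argument is close to $2\omega(k)\neq0$, so that part vanishes. Summing over the four short phonons multiplies $F/\Gamma$ by $-i\sqrt\ell\,\Gamma$. Thus $G=-i\sqrt\ell\,Q_F$, which proves \eqref{eq:cross}.

\paragraph{Conclusion.}
By (C) and \eqref{eq:out}, Lemma \ref{lem:escape} with $p=1$, $Z=X(t_2)$ and $P=X(t_3)$ gives $X(t_2)\equiv0$. Applying $\Theta$ to \eqref{eq:in} yields $U(t_1-t_0)\Theta X(t_1)\equiv\Theta X(t_0)$, and in these reflected states the probe is on the right. By (B), the same lemma gives $X(t_1)\equiv0$. Now \eqref{eq:cross} reduces to
$$|c_{12}|\sqrt\ell\ \big\|U_0(\lambda\ell)[Q_F]\big\|_*\lessapprox s^{17/8}\,.$$
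By \eqref{eq:c}, $c_{12}\sqrt\ell=(\alpha+\mathcal O(\e))s$ with $\alpha\ne0$. Dividing by this factor proves Theorem \ref{thm:deph}. \qed

\end{document}
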